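\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newcommand{\finproof}{\hfill\rule{5pt}{5pt}\medskip}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\one}{{\bf 1}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cJ}{{\cal J}}

\begin{document}

\begin{center}
{\Large\bf Product eigenvectors and spin transport in the easy-axis XXZ chain\\[1mm] at finite temperature and after a quench}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
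\end{center}

\centerline{\bf Abstract}\vspace{1mm}
Two bounds on spin transport are proved for the infinite spin-$1/2$ XXZ chain with anisotropy $|\Delta|>1$. In the zero-field Gibbs state at any nonzero temperature, the second moment of the spin correlation function is at most $Ct(\log t)^{25}$. This is the conjectured diffusive upper bound up to a logarithmic factor. After a quench from the N\'eel state, the variance of the magnetization of any interval is at most $C(\log t)^2$, which excludes power-law roughening in time. Both results come from the product eigenvectors of a tridiagonal pair. For the first one, the two eigenbases are glued into a single basis labelled by walks on a cycle, and the walk is shown to be mixing in every Gibbs state.\vspace{2mm}

{\small MSC: 82C10; 82C70; 81R50; 82B23}

{\small{\bf Keywords}: XXZ chain; Spin diffusion; Tridiagonal pair; Quantum quench}

\section{Introduction}
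Deriving diffusion from reversible microscopic dynamics is a basic problem of statistical mechanics. Among interacting quantum systems, the standard test case is the XXZ chain
\begin{equation}
H=\sum_{x\in\mathbb Z}h_x\ ,\qquad h_x=X_xX_{x+1}+Y_xY_{x+1}+\Delta Z_xZ_{x+1}\ ,
\end{equation}
where $X,Y,Z$ are the Pauli matrices; see the review \cite{review}. Let $\tau_t$ be its dynamics and $\omega$ its Gibbs state at inverse temperature $\beta$. The spin current is $j_x=-i[h_x,Z_x]$, and $\cJ_x(t)=\int_0^t\tau_{t'}(j_x)dt'$ is the spin carried across the bond $(x,x+1)$. Transport is measured by
\begin{equation}
\Sigma(t)=\sum_x\omega\big(\cJ_0(t)\cJ_x(t)\big)=\sum_xx^2\,{\rm Re}\,\omega\big((\tau_t(Z_x)-Z_x)Z_0\big)\ ,\label{Sigma}
\end{equation}
where the two expressions agree by the continuity equation. Growth like $t^2$ is ballistic and growth like $t$ is diffusive.

For $|\Delta|<1$, quasilocal charges produce ballistic transport \cite{Pro11}. For $|\Delta|>1$, diffusion is expected at every nonzero temperature. The evidence comes from numerics \cite{Zni}, from generalized hydrodynamics and kinetic theory \cite{DBD,GV,YKBI}, and from estimates based on the thermodynamic Bethe ansatz \cite{CS}. Lower bounds on the diffusion constant follow from quadratically extensive charges \cite{Pro14,MKP,Doy}. Such variational arguments give no upper bound, and we know of no published proof that $\Sigma(t)=O(t^{2-\delta})$ for some $\delta>0$.

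A related question arises far from equilibrium. Cecile, De Nardis and Ilievski \cite{CDI} found that, for $\Delta>1$, a quench from the N\'eel state produces subextensive fluctuations of the magnetization $M_I=\sum_{x\in I}Z_x$ of an interval. They studied these fluctuations numerically in terms of roughening exponents. To our knowledge the growth exponent has not been determined.

Our starting point is the work of Baseilhac \cite{Bas} on a family of tridiagonal pairs ${\cal W}_0,{\cal W}_1$ acting on $({\mathbb C}^2)^{\otimes N}$. He diagonalized each operator one site at a time. The eigenvectors are product vectors, and each factor depends on the earlier ones only through a partial sum of signs. Vectors of this type also appear in Baxter's vertex--face correspondence \cite{Bax}. Our aim is to use these partial sums as dynamical variables. For all $|\Delta|>1$ and $t\geq2$ we obtain
\begin{equation}
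\Sigma(t)\leq Ct(\log t)^{25}\quad\mbox{for every }\beta\ ,\qquad\qquad
\sup_I\,\langle\tau_t(M_I)^2\rangle_{\mbox{\scriptsize N\'eel}}\leq C(\log t)^2\ .
\end{equation}
These are Theorems \ref{main} and \ref{quench}. The first bound excludes every superdiffusive exponent. It does not show that $\Sigma(t)/t$ is bounded. The second shows that the growth exponent of the roughness is zero.

In Section 2 the eigenvectors of \cite{Bas} are put in a real form. In Section 3 the eigenbases of ${\cal W}_0$ and ${\cal W}_1$ are glued, which yields two almost conserved densities that cannot pass through each other. They make precise the single-file picture of \cite{GV,YKBI}. These densities are nonlocal, and the main difficulty is to control their correlations when $\beta\neq0$. This is done in Section 4. The theorems are proved in Section 5.

Some other ideas are borrowed. The link between $U_q(sl_2)$ and reflected walks is due to Biane \cite{Bia}, and our walk is a quantum analogue of the finite-capacity carrier of the box-ball system \cite{CrS}. Section 5.1 uses the point-splitting identity familiar from bilocal and $T\bar T$ deformations \cite{BBL,Zam}. Other hydrodynamic effects of quantum group symmetry are studied in \cite{Del}.\vspace{1mm}

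{\bf Convention}: Conjugation by $\prod_xZ_{2x}$ maps $H(\Delta)$ to $-H(-\Delta)$ and fixes every $Z_x$. We therefore take $\Delta=\cosh\eta$ with $\eta>0$, and allow any $\beta\in\mathbb R$. Constants $C,c>0$ depend on $\eta,\beta$ and may change from line to line. We write $M_y=M_{[1,y]}$ and $\sigma^\pm=(X\pm iY)/2$. The symbol $\one(\cdot)$ denotes a spectral projection, and $O(\cdot)$ refers to the operator norm. The standard facts (A1)--(A3) about spin chains are stated in Appendix A.

\section{Product eigenvectors and a conserved walk}
For $\alpha\in\mathbb R$ define
\begin{equation}
W_0=\sinh(\eta\alpha)\ ,\qquad W_x=W_{x-1}e^{\eta Z_x}+\sinh\eta\ X_x\ .\label{W}
\end{equation}
This is a self-adjoint form, at real deformation parameter, of the recursion for ${\cal W}_0$ in \cite{Bas}. Replacing $Z$ by $-Z$ gives the recursion for ${\cal W}_1$.

\begin{definition}\label{walk}
Let $(\epsilon_n)$ be a family of self-adjoint $2\times2$ matrices, each with eigenvalues $1$ and $-1$. Given $N_0$, the associated walk is defined as follows: on the subspace where $N_{x-1}=n$, put $N_x=n+\epsilon_n$, with $\epsilon_n$ acting on site $x$.
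\end{definition}
The operators $N_x$ commute. Their joint eigenvectors are product vectors, one for each sequence of steps $\pm1$. We call this orthonormal basis the path basis.

\subsection{One and two sites}
Put
\begin{equation}
\epsilon^+_n=\tanh(\eta n)Z+\sech(\eta n)X\ .
\end{equation}
Since $(\epsilon_n^+)^2=1$, the addition formula gives
\begin{equation}
\sinh(\eta n)e^{\eta Z}+\sinh\eta\ X=\sinh\big(\eta(n+\epsilon_n^+)\big)\ .\label{onesite}
\end{equation}
On two sites, introduce the bond operators of \cite{PS},
\[
e_x^\pm=h_x\pm\sinh\eta\,(Z_{x+1}-Z_x)\ .
\]
One has $e_1^+=\Delta-4\Delta\Pi$, where $\Pi$ is the orthogonal projection onto $|{\uparrow\downarrow}\rangle-e^{-\eta}|{\downarrow\uparrow}\rangle$. This vector is killed by $Z_1+Z_2$, by $\sigma_1^+e^{\eta Z_2}+\sigma_2^+$ and by the adjoint of the latter. Hence $e_1^+$ commutes with these three operators.

\subsection{Generalization}
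Let $N_x^+$ be the walk of $(\epsilon_n^+)$ with $N_0^+=\alpha$. Set
\[
H_m^+=\sum_{x=1}^{m-1}e_x^+\ ,\qquad \Xi_m=\tr e^{-\beta H_m^+}\ ,\qquad p_m(k)=\Xi_m^{-1}\tr\big(e^{-\beta H_m^+}\one(M_m=k)\big)\ .
\]

\begin{proposition}\label{oneside}
On $m$ sites the following hold.
\begin{enumerate}
\item $W_y=\sinh(\eta N_y^+)$, and $e_x^+$ commutes with $N_y^+$ for $y\neq x$.
\item In the Gibbs state of $H_m^+$, the law of $N_m^+-\alpha$ is $p_m$.
\item $e^{\eta M_{(x,m]}}\leq(m+1)\cosh(\eta N_m^+)$ for $0\leq x\leq m$.
\end{enumerate}
\end{proposition}

{\it Proof}: The formula for $W_y$ follows from (\ref{onesite}) by induction. By (\ref{W}),
\begin{equation}
W_y=\sinh(\eta\alpha)e^{\eta M_y}+\sinh\eta\,(E_y+E_y^\dagger)\ ,\qquad E_y=\sum_{x=1}^y\sigma_x^+e^{\eta M_{(x,y]}}\ .\label{Wsum}
\end{equation}
The two-site calculation shows that $e_x^+$ commutes with $M_y,E_y,E_y^\dagger$ for $y>x$. The case $y<x$ is trivial. This proves 1.

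The projection $\Pi_k=\one(N_m^+=\alpha+k)$ is smooth in $\alpha$ and commutes with $H_m^+$. Its rank on each eigenspace of $H_m^+$ is therefore constant. As $\alpha\to+\infty$ it tends to $\one(M_m=k)$, which proves 2.

Differentiate $W_m\Pi_k=\sinh(\eta(\alpha+k))\Pi_k$ in $\alpha$ and multiply on the left by $\Pi_k$. This gives
\[
\cosh(\eta\alpha)\,\Pi_ke^{\eta M_m}\Pi_k=\cosh(\eta(\alpha+k))\,\Pi_k\ .
\]
There are $m+1$ projections, so every positive operator $A$ satisfies $A\leq(m+1)\sum_k\Pi_kA\Pi_k$. This proves 3 for $x=0$. For general $x$, apply this case to the sites $(x,m]$ on each eigenspace of $N_x^+$.\finproof

\begin{corollary}\label{law}
As $m\to\infty$, $\max_kp_m(k)\to0$. For large $m$, one has $p_m(k)\geq c/\sqrt m$ whenever $|k|\leq\sqrt m$ and $k\equiv m$ mod $2$. For all $m\geq1$ and $u\geq0$, $\sum_{|k|>u}p_m(k)\leq Ce^{-cu^2/m}$.
\end{corollary}

{\it Proof}: By Appendix A, the tail bound holds and $M_m/\sqrt m$ has a nondegenerate Gaussian limit. The latter gives the first claim. The operators $E_m,E_m^\dagger,e^{\pm\eta M_m}$ generate a representation of $U_q(sl_2)$, $q=e^\eta$, on each eigenspace of $H_m^+$. Thus $p_m(-k)=p_m(k)\geq p_m(k+2)$ for $k\geq0$. Since $[\sqrt m,2\sqrt m]$ has probability at least $c$, the lower bound follows.\finproof

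\section{Gluing the two eigenbases}
Fix a large time $t$. Let $P$ be the least odd integer exceeding $(\log t)^{25/24}$, and put
\[
s=P/2\ ,\qquad \ell=\lceil t\rceil\ ,\qquad L=3\ell^3\ .
\]
A quantity is {\it negligible} if it is $O(t^{-n})$ for every $n$, uniformly in the site indices. We write $A\simeq B$ if $A-B$ is negligible. Note that $e^{-cP}$ is negligible.

Divide the cycle ${\mathbb Z}_P$ into the {\it lower half} $|n|<s/2$ and the {\it upper half} $|n-s|<s/2$. They meet at the two {\it borders} $\pm s/2$, which are not integers.

\begin{definition}
On the lower half put $\epsilon_n=\epsilon_n^+$ and $\gamma(n)=\sinh\eta$. On the upper half put $\epsilon_n=X\epsilon_{n-s}^+X$ and $\gamma(n)=-\sinh\eta$. Let $N_x\in{\mathbb Z}_P$ be the associated walk on ${\mathbb C}^P\otimes({\mathbb C}^2)^{\otimes L}$, where $N_0$ is the position operator of the auxiliary factor ${\mathbb C}^P$.
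\end{definition}
The lower half thus carries the eigenvectors of ${\cal W}_0$ and the upper half those of ${\cal W}_1$. We use the Hamiltonian
\[
H_L=\sum_{x=1}^{L-1}h_x-\gamma(N_0)Z_1\ ,\qquad\delta=i[H_L,\,\cdot\,]\ ,
\]
and denote its Gibbs state by $\omega_L$. For each value of $N_0$ it is an XXZ chain with a boundary field.

Let $\cA_y$ be the algebra generated by $N_0$ and the spins in $[1,y]$. Let $\cB_y$ be generated by $N_y$ and the spins in $(y,L]$. Then $\cA_y$ increases and $\cB_y$ decreases with $y$. These algebras do not commute, even at large separation.

\begin{lemma}\label{local}
There are uniformly bounded self-adjoint operators $k_x\in\cB_{x-1}\cap\cA_{x+1}$, $1\leq x<L$, such that $k_x$ commutes with $\cB_{x+1}$ and with $N_y$ for $y\neq x$, and
\begin{equation}
k_x\simeq h_x+\gamma(N_x)Z_{x+1}-\gamma(N_{x-1})Z_x\ .\label{k}
\end{equation}
Each $k_x$ is the same function of $N_{x-1}$ and the spins at $x,x+1$.
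\end{lemma}

{\it Proof}: Let $k_x$ be the block-diagonal part, with respect to $N_{x+1}$, of the right side of (\ref{k}). The algebraic properties are then clear. It remains to show that the discarded part is negligible on each subspace $N_{x-1}=n$.

If $n-1,n,n+1$ lie in the lower half, the right side is $e_x^+$ and nothing is discarded, by Proposition \ref{oneside}. If they lie in the upper half, it is $e_x^-$, and we conjugate by $X_xX_{x+1}$. Otherwise $n$ is next to a border. Then $\epsilon_{n-1},\epsilon_n,\epsilon_{n+1}$ all equal $\varsigma Z+O(e^{-\eta s/2})$ with a common sign $\varsigma$. Up to negligible errors, the spectral projections of $N_{x+1}$ are those of $n+\varsigma(Z_x+Z_{x+1})$, and the right side is $h_x$ plus a function of $Z_x,Z_{x+1}$. These commute.\finproof

With $k_L=-\gamma(N_{L-1})Z_L$, summing (\ref{k}) gives
\[
H_L\simeq\tilde H_L:=\sum_{x=1}^Lk_x\ .
\]
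In the path basis $k_x$ involves only the positions $n_{x-1},n_x,n_{x+1}$. Extending it by zero to triples that are not paths, we may view $\tilde H_L$ as the restriction of a finite-range Hamiltonian to an invariant subspace. So (A2) applies to it, uniformly in $P$.

Summing (\ref{k}) only over the bonds before $x$ gives, for $1\leq x<L$ and $|\phi|\leq P$,
\begin{equation}
\delta\phi(N_x)\simeq i\big[h_x-\gamma(N_{x-1})Z_x\,,\,\phi(N_x)\big]\ .\label{eom}
\end{equation}

We now fold the cycle. Put $F_x=\dist(N_x,P{\mathbb Z})\in[0,s]$ and
\[
d_x=F_x-F_{x-1}-Z_x\ ,\qquad J_x=i\big[h_x-\gamma(N_{x-1})Z_x\,,\,d_x\big]\ .
\]
Both commute with $N_{x-1}$. On the subspace $N_{x-1}=n$,
\begin{equation}
\|d_x\|+\|J_x\|\leq Cg(n)\ ,\qquad g(n)=e^{-\eta\dist(n,s{\mathbb Z})}\ .\label{profile}
\end{equation}
Indeed, away from $s{\mathbb Z}$ the folding map has slope $\varsigma=\pm1$, and $\epsilon_n=\varsigma Z+O(g(n))$ with the same sign. So $F_x$ follows the magnetization, except near $0$ and $s$ where it is reflected. Since $\delta M_x=-j_x$, equation (\ref{eom}) gives $\delta(F_x-M_x)\simeq J_x$. Therefore
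\begin{equation}
j_x\simeq J_x-\delta F_x\ ,\qquad\delta d_x\simeq J_x-J_{x-1}\ .\label{jJ}
\end{equation}

Let $\vartheta_x$ be the projection on which $N_x$ lies in the lower half. We separate the two reflections by setting
\[
a_x=\vartheta_{x-1}d_x\ ,\quad b_x=(\vartheta_{x-1}-1)d_x\ ,\quad J_x^a=\vartheta_{x-1}J_x\ ,\quad J_x^b=(\vartheta_{x-1}-1)J_x\ .
\]
These are uniformly bounded self-adjoint elements of $\cB_{x-1}\cap\cA_{x+1}$, with $d=a-b$ and $J=J^a-J^b$.

\begin{proposition}\label{twolaws}
For $2\leq x<L$,
\[
\delta a_x\simeq J_x^a-J_{x-1}^a\ ,\qquad\delta b_x\simeq J_x^b-J_{x-1}^b\ ,\qquad a_xJ_x^b=0\ ,\qquad J_{x-1}^ab_x\simeq0\ .
\]
\end{proposition}

{\it Proof}: By (\ref{jJ}) and the Leibniz rule,
\[
\delta a_x\simeq J_x^a-J_{x-1}^a+(\delta\vartheta_{x-1})d_x-(\vartheta_{x-1}-\vartheta_{x-2})J_{x-1}\ .
\]
Replace $\delta\vartheta_{x-1}$ using (\ref{eom}). The last two terms then commute with $N_{x-2}$ and vanish unless $N_{x-2}$ is next to a border. There they are negligible by (\ref{profile}). The same reasoning applies to $J_{x-1}^ab_x$. The equation for $b_x$ follows from $b=a-d$, and $a_xJ_x^b=0$ by definition.\finproof

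\section{The glued walk at finite temperature}
\subsection{Transition weights}
On $m\leq L$ sites with $N_0=n$, put $K_m=\sum_{x<m}k_x$ and
\[
z_m(n,n')=\Xi_m^{-1}\tr\big(e^{-\beta K_m}\one(N_m=n')\big)\ .
\]
By (\ref{k}), $K_m=H_m^++O(1)$. Hence
\begin{equation}
c\leq\sum_{n'}z_m(n,n')\leq C\ .\label{rows}
\end{equation}

\begin{lemma}\label{harnack}
For $m=\lfloor s/4\rfloor$ one has $\max z_m\to0$ as $t\to\infty$. For large $t$ there is $r\leq P^2$ such that $P^{-2}\leq z_r(n,n')\leq C$ for all $n,n'$.
\end{lemma}

{\it Proof}: We compare with the walk of Section 2. Take $|n|<s/2$ and $\alpha=n$. The upper half is treated in the same way, after conjugating by $\prod X_x$ and taking $\alpha=n-s$.

Let $V$ and $V^+$ be the unitaries that send a sequence of steps to its path vector, for the glued walk and for $N^+$ respectively. We choose the eigenvectors of $\cos\theta\,Z+\sin\theta\,X$ smoothly in $\theta\in[0,\pi]$. Write $n_x\in\mathbb Z$ for $n$ plus the first $x$ steps. Both unitaries are products of one-site rotations, the rotation at $x$ being controlled by $n_{x-1}$.

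The operator
\[
V^\dagger e_x^+V-V^{+\dagger}e_x^+V^+
\]
is uniformly bounded and commutes with $n_{x-1}$. It is negligible where $|n_{x-1}|\leq3s/4$. Indeed, there the rotations at $x,x+1$ agree up to $O(e^{-\eta s/4})$. Moreover, $e_x^+$ conjugated by those two rotations of $V^+$ preserves $n_{x+1}$, so it commutes with all later rotations of either unitary. It follows that
\begin{equation}
\pm\big(V^\dagger K_mV-V^{+\dagger}H_m^+V^+\big)\leq C+C\sum_{y<m}\one(|n_y-n|>s/4)\ .\label{compare}
\end{equation}
Both operators on the left preserve $n_m$. For $m=\lfloor s/4\rfloor$ the last sum vanishes. Proposition \ref{oneside} then gives $z_m(n,n+k)\leq Cp_m(k)$ for $|k|\leq m$, and the first claim follows from Corollary \ref{law}.

Next take $m=\lfloor s^2/(D\log s)\rfloor$, with $D$ a large constant. By (A2), deleting $e_y^+$ from $H_m^+$ changes probabilities by at most a constant factor. So in the Gibbs state of $H_m^+$ the event $|N_y^+-n|>s/4$ has probability at most $Ce^{-cs^2/m}\leq Cs^{-3}$.

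Let $|k|\leq\sqrt m$ and $k\equiv m$ mod $2$. Conditioning on $n_m=n+k$ multiplies probabilities by at most $C\sqrt m$. The right side of (\ref{compare}) therefore has bounded conditional mean. The Peierls--Bogoliubov inequality in the sector $n_m=n+k$ gives
\begin{equation}
z_m(n,n+k)\geq cp_m(k)\geq c/\sqrt m\ .\label{short}
\end{equation}

Put $R=\lceil4P/\sqrt m\rceil=O(\sqrt{\log P})$ and $r=Rm\leq P^2$. Deleting the $R-1$ terms $k_m,k_{2m},\dots$ from $K_r$ shows that $z_r\geq c^R(z_m)^R$ entrywise, where $(z_m)^R$ is the matrix power.

Since $P$ is odd, there is an integer $k$ with $|k|\leq P$, $k\equiv n'-n$ mod $P$ and $k\equiv r$ mod $2$. Choose each of the first $R-1$ displacements within $\sqrt m/(2R)$ of $k/R$, with the parity of $m$. Choose the last one so that the total is $k$. Then (\ref{short}) applies to all of them, and
\[
z_r(n,n')\geq(c\sqrt m/R)^{R-1}(c/\sqrt m)^R\geq P^{-1-o(1)}\ .
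\]
The upper bound is (\ref{rows}).\finproof

\subsection{Decay of correlations}
The next proof compares two copies of the system, in the spirit of disagreement percolation \cite{vdB}. The order of the operators in the statement matters.

\begin{proposition}\label{mixing}
Put $\xi=4P^{11}$. For $y+\xi\leq L$, and for $A\in\cA_y$ and $B,B'\in\cB_{y+\xi}$ of norm at most one,
\[
\omega_L(BAB')\simeq\omega_L(A)\,\omega_L(BB')\ ,
\]
uniformly in $A,B,B'$.
\end{proposition}

{\it Proof}: We may replace $H_L$ by $\tilde H_L$, since this changes the state negligibly in norm. Let $\nu=P^5$, $w=P^6$, and let $r$ be as in Lemma \ref{harnack}. Set $y_1=y+1$ and
\[
u_i=y_i+w\ ,\qquad v_i=u_i+r\ ,\qquad y_{i+1}=v_i+w\qquad(1\leq i\leq\nu)\ .
\]
All these points lie between $y$ and $y+\xi$.

Delete the terms $k_{y_1},\dots,k_{y_{\nu+1}}$ from $\tilde H_L$. The Gibbs weight becomes a commuting product $G_0G_1\cdots G_{\nu+1}$. Here $G_i=\exp(-\beta\sum_{y_i<x<y_{i+1}}k_x)$ for $1\leq i\leq\nu$, and $G_0,G_{\nu+1}$ are the outer pieces. Restoring the terms one at a time and applying (A2), we obtain
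\[
\big\|e^{-\beta\tilde H_L}-\varrho\big\|_1\leq C^\nu e^{-w}\tr e^{-\beta\tilde H_L}\ ,\qquad\varrho={\cal E}\,G_0\cdots G_{\nu+1}\,{\cal E}^\dagger\ .
\]
Here ${\cal E}=\prod_i{\cal E}_i$, and ${\cal E}_i$ is generated by the $k_x$ with $|x-y_i|<w$. As $C^\nu e^{-w}$ is negligible, it suffices to treat $\varrho$.

Deleting also $k_{u_i}$ and $k_{v_i}$ turns $G_i$ into a commuting product $G_i^{l}G_i^{m}G_i^{r}$ of left, middle and right pieces. By (A2) it lies between $cG_i$ and $CG_i$. Define
\[
Q_i=G_i^m\,z_r(N_{u_i},N_{v_i})^{-1}\ ,\qquad\Gamma_i=c_0P^{-2}\,G_i^lQ_iG_i^r\ .
\]
For a small constant $c_0$, Lemma \ref{harnack} gives
\begin{equation}
cP^{-2}G_i\leq\Gamma_i\leq G_i\ .\label{doeblin}
\end{equation}
The operators $G_i,\Gamma_i$ commute with $G_j,\Gamma_j$ for $j\neq i$. For $S\subset\{1,\dots,\nu\}$, let $\varrho_S$ be $\varrho$ with $G_i$ replaced by $\Gamma_i$ for all $i\in S$.

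We claim that for $S\neq\emptyset$
\begin{equation}
\tr(\varrho_SBAB')\tr\varrho_S=\tr(\varrho_SA)\tr(\varrho_SBB')\ .\label{factor}
\end{equation}
Pick $i\in S$. By Lemma \ref{local}, $\varrho_S=\varrho^lQ_i\varrho^r$, where $\varrho^l\in\cA_{u_i}$ commutes with $\cB_{u_i}$, $Q_i\in\cB_{u_i}\cap\cA_{v_i}$ commutes with $\cB_{v_i}$, and $\varrho^r\in\cB_{v_i}$. Hence
\[
\tr(\varrho_SBAB')=\tr\big(A\varrho^l\;Q_i\;B'\varrho^rB\big)\ .
\]
The partial trace of $B'\varrho^rB$ over the sites beyond $v_i$ is a function $f(N_{v_i})$. By the definition of $z_r$, the partial trace of $Q_if(N_{v_i})$ over $(u_i,v_i]$ is the scalar $\Xi_r\sum_{n'}f(n')$, whatever the value of $N_{u_i}$. The full trace is thus a function of $A$ times a function of $(B,B')$, which implies (\ref{factor}).

Consider now, on two copies of the system,
\[
\Omega=\sum_S(-1)^{|S|}\varrho_S\otimes\varrho_S\ .
\]
It is obtained from $\varrho\otimes\varrho$ by replacing each $G_i\otimes G_i$, $1\leq i\leq\nu$, by $G_i\otimes G_i-\Gamma_i\otimes\Gamma_i$. By (\ref{doeblin}),
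\[
0\leq\Omega\leq(1-cP^{-4})^\nu\,\varrho\otimes\varrho\leq e^{-cP}\varrho\otimes\varrho\ .
\]
Take the trace of $\Omega$ against $BAB'\otimes1-A\otimes BB'$. By (\ref{factor}) only $S=\emptyset$ contributes. Hence
\[
\big|\tr(\varrho BAB')\tr\varrho-\tr(\varrho A)\tr(\varrho BB')\big|\leq2e^{-cP}(\tr\varrho)^2\ ,
\]
and the assertion follows.\finproof

Call $[L/4,3L/4]$ the {\it bulk}, and let $\Lambda=(\ell^3,2\ell^3]$. Define
\[
\sd(T)^2=\omega_L(T^\dagger T)-|\omega_L(T)|^2\ .
\]
Then $\sd$ is a seminorm, invariant under the dynamics of $H_L$.

\begin{corollary}\label{variance}
Let $A_x,B_x\in\cB_{x-1}\cap\cA_{x+1}$ be self-adjoint and uniformly bounded, with negligible means in the bulk. If $|f_i|\leq1$, then
\[
\sd\Big(\sum_{x\in\Lambda}\sum_{i=1}^{\ell+1}f_iA_{x-i}B_x\Big)\leq C\xi\ell^2\ .
\]
\end{corollary}

{\it Proof}: The square is a sum, with bounded coefficients, of the terms
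\[
\omega_L(B_xA_yA_{y'}B_{x'})-\omega_L(B_xA_y)\,\omega_L(A_{y'}B_{x'})\ ,\qquad y<x\ ,\quad y'<x'\ .
\]
Split the four sites into clusters at all gaps larger than $\xi+2$. Since $y<x$ and $y'<x'$, the operators of the leftmost cluster are consecutive in the product. Proposition \ref{mixing} therefore factors them out, and the argument can be repeated for the next cluster.

A term is thus negligible if some cluster has one element, or if the clusters are $\{y,x\}$ and $\{y',x'\}$. There remain $O(|\Lambda|\xi^3)$ terms with one cluster, and $O(|\Lambda|\ell\xi^2)$ terms with two clusters that each contain a primed and an unprimed site. Finally $|\Lambda|=\ell^3$ and $\xi\leq\ell$.\finproof

\subsection{Mean densities}
Let $\chi=\sum_x\omega(Z_0Z_x)$. It is positive by Appendix A.

\begin{proposition}\label{mean}
One has $\omega_L(J_x^a)=\omega_L(J_x^b)=0$. There is a number $\rho$ such that $\omega_L(a_x)\simeq\rho\simeq\omega_L(b_x)$ throughout the bulk, and $P\rho\to\chi$ as $t\to\infty$.
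\end{proposition}

{\it Proof}: The density matrix is real, while $J_x^a,J_x^b$ are imaginary and self-adjoint. This gives the first claim.

We next show that means are constant in the bulk. Let $T_x$ be a fixed function of $N_{x-1}$ and the spin at $x$, of norm at most $P^2$. Delete $k_1$ from $\tilde H_L$. Since $N_1$ is uniform under the trace, the resulting Gibbs state restricts on $\cB_1$ to a shifted copy of that of $\tilde H_{L-1}$. An unshifted copy is obtained instead by modifying the last two terms of $\tilde H_L$.

By (A2), either state is negligibly close to $\omega_L(E\,\cdot\,)/\omega_L(E)$. Here $\|E\|\leq C$, $|\omega_L(E)|\geq c$, and $E$ lies in $\cA_{\lfloor L/8\rfloor}$ or $\cB_{\lceil7L/8\rceil}$ respectively. Proposition \ref{mixing} gives
\[
\omega_L(T_{x+1})\simeq\omega_{L-1}(T_x)\simeq\omega_L(T_x)\ .
\]
Thus the means of $a_x,b_x,F_x,F_x^2$ are constant in the bulk up to negligible errors. As $\omega_L(Z_x)\simeq0$ by (A3), we get $\omega_L(d_x)\simeq0$. So $a_x$ and $b_x$ have a common mean $\rho$.

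To compute $\rho$, we first show that the walk is rarely near $s\mathbb Z$. Let $m=\lfloor s/4\rfloor$ and delete $k_{x-m},k_x$ from $\tilde H_L$. By (A2), probabilities change by at most a constant factor. The weight of $N_x=n$ becomes
\[
\sum_{n'}\lambda(n')z_m(n',n)\lambda'(n)\ ,
\]
where $\lambda,\lambda'$ are the partition functions of the outer pieces. By (\ref{k}), the values $\lambda'(n)$ agree up to a constant factor. Then (\ref{rows}) and Lemma \ref{harnack} give $\max_n\omega_L(\one(N_x=n))\to0$. Since $\sum_n g(n)^{1/2}\leq C$,
\begin{equation}
\omega_L\big(g(N_x)^{1/2}\big)\to0\qquad\mbox{uniformly in the bulk.}\label{rare}
\end{equation}

Take $x=\lfloor L/2\rfloor$. As $F_{x-1}$ commutes with $Z_x$ and $d_x$,
\[
F_x^2-F_{x-1}^2=2F_{x-1}Z_x+1-2sb_x+\Big(2F_{x-1}a_x+2(s-F_{x-1})b_x+(Z_x+d_x)^2-1\Big)\ .
\]
By (\ref{profile}) the bracket is bounded in absolute value by $Cg(N_{x-1})^{1/2}$. Taking means,
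\[
P\rho=1+2\omega_L(F_{x-1}Z_x)+o(1)\ .
\]
Now write $F_{x-1}=F_0+\sum_{y<x}(Z_y+d_y)$, and apply (A3) for each value of $N_0$. The term $F_0$ contributes negligibly. The term $y$ contributes at most $Ce^{-c(x-y)}$, up to a negligible error. For fixed $x-y$, (\ref{profile}) and (\ref{rare}) give $\omega_L(d_yZ_x)\to0$. By dominated convergence, $P\rho\to1+2\sum_{i\geq1}\omega(Z_0Z_i)=\chi$.\finproof

\section{Bounds on spin transport}
\subsection{Equilibrium}
\begin{theorem}\label{main}
For every $|\Delta|>1$ and every $\beta\in\mathbb R$ there is a constant $C$ such that $\Sigma(t)\leq Ct(\log t)^{25}$ for all $t\geq2$.
\end{theorem}

{\it Proof}: It suffices to treat large $t$. Put $\tilde a_x=a_x-\rho$, $\tilde b_x=b_x-\rho$ and
\[
U_x=\sum_{i=1}^\ell\Big(1-\frac{i-1}\ell\Big)\tilde a_{x-i}\ ,\qquad\bar a_x=\frac1\ell\sum_{i=1}^\ell\tilde a_{x-i}\ ,\qquad\bar J_x=\frac1\ell\sum_{i=1}^\ell J^a_{x-i-1}\ .
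\]
Then $U_{x+1}-U_x=\tilde a_x-\bar a_x$, and Proposition \ref{twolaws} gives $\delta U_x\simeq J_{x-1}^a-\bar J_x$. Hence
\[
\delta(U_x\tilde b_x)\simeq\big(J_{x-1}^a\tilde b_x-\tilde a_xJ_x^b\big)-\bar J_x\tilde b_x+\bar a_xJ_x^b+\big(U_{x+1}J_x^b-U_xJ_{x-1}^b\big)\ .
\]
By the last two relations of Proposition \ref{twolaws}, the first bracket is $\simeq-\rho(J_{x-1}^a-J_x^b)$. It is therefore linear in the currents.

Sum over $x\in\Lambda$. The last bracket telescopes to $O(\ell)$. Using $J=J^a-J^b$ and (\ref{jJ}), we find
\begin{equation}
\rho\sum_{x\in\Lambda}j_x=-\delta\sum_{x\in\Lambda}\big(U_x\tilde b_x+\rho F_x\big)+\sum_{x\in\Lambda}\big(\bar a_xJ_x^b-\bar J_x\tilde b_x\big)+O(\ell)\ .\label{key}
\end{equation}
Corollary \ref{variance} and Proposition \ref{mean} give
\[
\sd\Big(\sum_{x\in\Lambda}U_x\tilde b_x\Big)\leq C\xi\ell^2\ ,\qquad\sd\Big(\sum_{x\in\Lambda}\big(\bar a_xJ_x^b-\bar J_x\tilde b_x\big)\Big)\leq C\xi\ell\ .
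\]
Proposition \ref{mixing} gives $\sd(\rho\sum_\Lambda F_x)\leq C(\xi\ell^3)^{1/2}$.

Evolve (\ref{key}) with $H_L$ and integrate over $[0,t]$. The term with $\delta$ contributes only its values at times $0$ and $t$. Since $t\leq\ell$ and $\rho\geq c/P$, the integrated current of the finite chain, summed over $\Lambda$, has $\sd$ at most $CP\xi\ell^2$.

The interval $\Lambda$ is at distance $\ell^3$ from both ends. By (A1) and (A3) we may pass to $\tau_t$ and $\omega$ at a negligible cost. Since $\omega(j_x)=0$,
\[
\omega\Big(\Big(\sum_{x\in\Lambda}\cJ_x(t)\Big)^2\Big)\leq CP^2\xi^2\ell^4\ .
\]
The same two facts give $|\omega(\cJ_0(t)\cJ_x(t))|\leq Ct^2\min(1,e^{Ct-c|x|})$. The left side is therefore $\ell^3\Sigma(t)+O(\ell^4)$. We conclude that $\Sigma(t)\leq CP^{24}\ell\leq Ct(\log t)^{25}$.\finproof

\subsection{The N\'eel quench}
Call a state $\varphi$ of the infinite chain {\it flat} if there is a number $D$ such that $\varphi(\one(|M_I|>D))=0$ for every finite interval $I$. The N\'eel state is flat with $D=1$. The product of nearest-neighbour singlets is flat with $D=2$.

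\begin{theorem}\label{quench}
Let $|\Delta|>1$ and let $\varphi$ be flat. There is a constant $C$, depending only on $\Delta$ and $D$, such that
\[
\varphi\big(\tau_t(M_I)^2\big)\leq C\big(\log(2+|t|)\big)^2
\]
for every finite interval $I$ and every $t\in\mathbb R$.
\end{theorem}

{\it Proof}: For $I=(x,y]$ one has $\tau_t(M_I)=M_I+\cJ_x(t)-\cJ_y(t)$. So it suffices to bound $\varphi(\cJ_x(t)^2)$ uniformly in $x$. Let $R=\lceil C_1(1+|t|)\rceil$ with $C_1$ large, and $m=2R$. Translates of $\varphi$ are flat, so we may take $x=R$.

Let $T^\pm$ be $M_{(R,m]}$ evolved for time $t$ with $\sum_{y=1}^{m-1}e_y^\pm$. Both Hamiltonians are XXZ chains with boundary fields along $Z$. By (A1),
\begin{equation}
T^\pm=M_{(R,m]}+\cJ_R(t)+O(e^{-cR})\ .\label{T}
\end{equation}

Take $\alpha=0$ in Section 2. The operator $\cosh(\eta N_m^+)=(1+W_m^2)^{1/2}$ commutes with $H_m^+$. By (\ref{Wsum}) and flatness, $\varphi(W_m^2)^{1/2}\leq me^{\eta D}\sinh\eta$. Part 3 of Proposition \ref{oneside} now gives
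\[
\varphi\big(e^{\eta T^+}\big)\leq(m+1)\,\varphi\big((1+W_m^2)^{1/2}\big)\leq Cm^2\ .
\]
Flipping all spins gives $\varphi(e^{-\eta T^-})\leq Cm^2$. By Markov's inequality, the positive part of $T^+$ and the negative part of $T^-$ have second moments at most $C(\log m)^2$.

For self-adjoint operators, $\||A|-|B|\|\leq\|A^2-B^2\|^{1/2}$. By (\ref{T}) and $\|T^\pm\|\leq R$, the negative parts of $T^+$ and $T^-$ therefore differ by $O(1)$. So $\varphi((T^+)^2)\leq C(\log m)^2$. Equation (\ref{T}) and flatness give the same bound for $\cJ_R(t)$.\finproof

\begin{remark}
The exponent $25$ has not been optimized, and according to \cite{DBD,GV} the logarithm in Theorem \ref{main} should be absent. Theorem \ref{quench} gives a variance $O((\log|I|)^2)$ at all times polynomial in $|I|$. It does not control the limit $t\to\infty$ at fixed $I$.
\end{remark}

\vspace{3mm}
\centerline{\bf\large Appendix A: Standard facts on spin chains}\vspace{3mm}

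\noindent{\bf (A1)} \cite{LR}. Evolve a two-site observable $A$ for time $t$ with two XXZ Hamiltonians, finite or infinite, with bounded boundary fields. If the Hamiltonians agree within distance $d$ of its support, the results differ by at most $C\|A\|e^{C|t|-d}$.\vspace{1mm}

\noindent{\bf (A2)} \cite{Ara,BCP}. Let $K,K'$ be Hamiltonians on a finite chain, with interactions of bounded range and strength, which differ only in a bounded number of terms around a site $y$. For real $|z|\leq|\beta|$, the operator $e^{-zK}e^{zK'}$ and its inverse have norm at most $C$. It changes by at most $Ce^{-w}$ when only the terms at distance less than $w$ from $y$ are kept. The constants do not depend on the length or on the local dimension. In particular, $ce^{-\beta K'}\leq e^{-\beta K}\leq Ce^{-\beta K'}$.\vspace{1mm}

\noindent{\bf (A3)} \cite{Ara,BCP}. The KMS state $\omega$ is unique. It is therefore invariant under translations, reflections and spin flip, and $\omega(Z_x)=\omega(j_x)=0$. In $\omega$, and in the Gibbs states of finite XXZ chains, observables $A,B$ supported in intervals at distance $d$ have covariance at most $C\|A\|\|B\|e^{-cd}$. If $A$ is supported at distance $d$ from the ends, its finite-volume mean is within $C\|A\|e^{-cd}$ of $\omega(A)$. Bounded boundary fields are allowed, since (A2) absorbs them. The pressure is real analytic in the magnetic field. Evolution in complex time maps local observables to exponentially localized ones.\vspace{2mm}

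We derive the three consequences used in the text.

First, $\chi>0$. The form $\sum_x\big(\omega(A^\dagger B_x)-\omega(A^\dagger)\omega(B)\big)$, with $B_x$ the translate of $B$, is positive semidefinite. If $\chi=0$, the Cauchy--Schwarz inequality gives $\sum_x\omega(AZ_x)=0$ for every exponentially localized $A$. Put $S=\tau_{i\beta}(\sigma_0^+)$. The KMS condition gives
\[
\omega(\sigma_0^+\sigma_0^-M_I)=\omega(\sigma_0^-SM_I)+\omega(\sigma_0^-[M_I,S])\ .
\]
As $I\uparrow\mathbb Z$, this becomes $0=2\omega(\sigma_0^-S)=2\omega(\sigma_0^+\sigma_0^-)=1$, a contradiction.

Second, in the Gibbs state of $H_m^+$, (A3) shows that $M_m$ has mean $O(1)$, variance $\chi m+O(1)$, and each higher cumulant $O(m)$. So $M_m/\sqrt m$ converges in law to a centred Gaussian of variance $\chi$.

Third, cutting a bond changes $\log\tr e^{-\beta H_m^++\theta M_m}$ by $O(1)$. This logarithm is therefore $m\,\psi(\theta)+O(1)$, where the pressure $\psi$ is even and analytic. Since $M_m$ commutes with $H_m^+$, we get $\sum_kp_m(k)e^{\theta k}\leq Ce^{C\theta^2m}$ for $|\theta|\leq1$. Markov's inequality gives the tail bound of Corollary \ref{law}.

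\end{document}
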